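\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem*{conj}{Conjecture}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\vv}{\mathfrak v}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\calU}{\mathcal U}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}

\begin{document}

\title{A finiteness theorem for the Lindemann-Weierstrass conjecture on commutative algebraic groups}
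\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lindemann-Weierstrass theorem has a conjectural extension to every commutative algebraic group $G$ over $\Qbar$: the exponential of an algebraic tangent vector should satisfy no algebraic relation besides those imposed by subgroups. Philippon and W\"ustholz proved this in 1983 for powers of an elliptic curve with complex multiplication. Without complex multiplication it is open even for the square of an elliptic curve. We prove that, for every $G$, it holds up to finitely many exceptional families in each degree. No bound is imposed on heights, and the number fields may vary. In particular:

$(1)$ a non-constant abelian function on a simple abelian variety takes algebraic values of bounded degree at only finitely many algebraic points of bounded degree;

$(2)$ for any Weierstrass function $\wp$ with algebraic invariants, only finitely many pairs of independent algebraic numbers $\alpha,\beta$ of bounded degree give rise to a relation of bounded degree over $\Q$ between $\wp(\alpha)$ and $\wp(\beta)$.

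The proof treats the coefficients of the relation as additional variables, so that one auxiliary polynomial serves for all relations at once. It ends with a multiplicity estimate and a functional transcendence lemma of Ax's type.
\end{abstract}

\section{Introduction}

Throughout, $\Qbar$ is embedded in $\C$, and $G$ is a connected commutative algebraic group of dimension $g$ over a number field $K$. We write $\g$ for its Lie algebra and $\exp:\g(\C)\to G(\C)$ for its exponential map. We let $V$ be the largest vector subgroup of $G$ and $\vv=\Lie V$. The quotient $G/V$ is a semi-abelian variety, and $\exp$ is algebraic on $\vv$. We are interested in the algebraic relations between the coordinates of $\exp(u)$ for $u\in\g(\Qbar)$.

When $G$ is a torus, they have been known since 1885.

\begin{theo}[Lindemann-Weierstrass]
If $\alpha_1,\ldots,\alpha_n\in\Qbar$ are linearly independent over $\Q$, then $e^{\alpha_1},\ldots,e^{\alpha_n}$ are algebraically independent.
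\end{theo}

For an arbitrary group, Lang \cite{Lang} extended the work of Schneider and obtained one transcendental coordinate.

\begin{theo}[Lang, 1962]\label{th:lang}
If $u\in\g(\Qbar)$ and $u\notin\vv$, then $\exp(u)\notin G(\Qbar)$.
\end{theo}

An elliptic analogue of the first theorem came twenty years later \cite{Ph83,Wu}.

\begin{theo}[Philippon, W\"ustholz, 1983]
Let $\wp$ be a Weierstrass function with algebraic invariants and complex multiplication by a field $k$. If $\alpha_1,\ldots,\alpha_n\in\Qbar$ are linearly independent over $k$, then $\wp(\alpha_1),\ldots,\wp(\alpha_n)$ are algebraically independent.
\end{theo}

The following is expected in general.

\begin{conj}
For any $u\in\g(\Qbar)$ there is a connected algebraic subgroup $H$ of $G$ such that $u\in\Lie H+\vv$ and such that the Zariski closure of $\exp(u)$ over $\Qbar$ is $\exp(u)+H$.
\end{conj}

Its case involving the functions $e^z$, $\wp(z)$ and $\zeta(z)$ is stated by Bertolin and Waldschmidt \cite[Conjecture 2.3]{BW}. Bertolin \cite{Be} has announced the joint independence of values of $e^z$ and $\wp(z)$ under complex multiplication, and Bertrand and Pillay \cite{BP} studied the analogue over function fields.

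Without complex multiplication, Gel'fond's method gives about half of the expected transcendence degree at best; see \cite{Wa86,Wa08}. It does not exclude a single relation, such as $\wp(\alpha)\wp(\beta)\in\Q$. The theorems of Schneider-Lang and Bombieri \cite{Bo} do not exclude it either, since they concern points at which {\em all} the functions involved take algebraic values.

Our result deals with such single relations. Fix a projective embedding of $G$ as in \S\ref{sec:facts}, and complex numbers $\xi_1,\ldots,\xi_t$. The main case is $t=1$, $\xi_1=1$. A {\em relation of size $D$} is a pair $(u,\phi)$ such that, for some extension $L/K$ of degree at most $D$:
\begin{enumerate}
\item[$(i)$] $u\in\g(L)$;
\item[$(ii)$] $\phi=\xi_1\phi_1+\cdots+\xi_t\phi_t$, where the $\phi_l$ are forms of degree $D$ with coefficients in $L$;
\item[$(iii)$] $\phi(\exp(u))=0$.
\end{enumerate}
Let $u_0\in\g(\Qbar)$, and let $H$ be a connected algebraic subgroup of $G$ defined over $\Qbar$. We say that $(u_0,H)$ {\em accounts for} $(u,\phi)$ if
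$$u\in u_0+\Lie H+\vv\qquad\text{and}\qquad\phi\text{ vanishes on }\exp(u)+H.$$
The Conjecture says that every relation with algebraic coefficients is accounted for by a pair of the form $(0,H)$.

\begin{theo}\label{th:main}
For any $G$ and any $D\geq1$, there are finitely many pairs $(u_1,H_1),\ldots,(u_J,H_J)$ such that every relation of size $D$ is accounted for by one of them.
\end{theo}

Neither the height of $u$ nor that of $\phi$ is bounded here, and $L$ depends on the relation. Below, the degree of $u\in\g(\Qbar)$ is $[K(u):K]$.

\begin{coro}\label{cor:simple}
Let $G$ be a geometrically simple abelian variety, let $F_1,\ldots,F_g\in K(G)$ be algebraically independent, and let $d\geq1$. For all but finitely many $u\in\g(\Qbar)$ of degree at most $d$, the $F_i$ are regular at $\exp(u)$ and their values there are not a zero of any non-zero polynomial of degree at most $d$ with integer coefficients.
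\end{coro}

\begin{coro}\label{cor:ell}
Let $\wp$ and $\zeta$ be the Weierstrass functions of an elliptic curve $E$ with algebraic invariants, and let $d\geq1$. Call two complex numbers {\em $d$-dependent} if they are a zero of a non-zero polynomial of $\Z[X,Y]$ of degree at most $d$. Among non-zero algebraic numbers $\alpha,\beta$ of degree at most $d$, there are only finitely many:
\begin{enumerate}
\item[$(i)$] pairs $(\alpha,\beta)$, linearly independent over ${\rm End}\,E$, such that $\wp(\alpha)$ and $\wp(\beta)$ are $d$-dependent;
\item[$(ii)$] pairs $(\alpha,\beta)$ such that $e^\alpha$ and $\wp(\beta)$ are $d$-dependent;
\item[$(iii)$] numbers $\alpha$ such that $\wp(\alpha)$ and $\zeta(\alpha)$ are $d$-dependent.
\end{enumerate}
\end{coro}

We do not prove the Conjecture itself. It predicts that the finite sets in Corollary~\ref{cor:ell} are empty, and our method neither shows this nor bounds the heights of their elements.

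Let us describe the proof. We construct a polynomial in $z\in\g$, $x\in G$ and the coefficients $c$ of a variable form $\phi_c$. It vanishes to high order along the universal hypersurface $\{z=0,\ \phi_c(x)=0\}$ and depends on no particular relation. Each relation then forces a zero of high order at an {\em algebraic} point, so that no criterion for algebraic independence is needed. Enough such zeros contradict B\'ezout's theorem.

The use of extra parameters is in the spirit of Chudnovsky's graded Pad\'e approximants \cite{Ch}, as developed for $E$-functions in \cite{Zu,FR}. Addition formulas keep the degrees of derivatives bounded, as in the Baker-Coates-Anderson trick. The multiplicity estimate follows the pattern of \cite{Ph86,Fa}, and the functional lemma goes back to Ax \cite{Ax}.

\medskip

Section \ref{sec:facts} collects the tools we need, and \S\ref{sec:ax} contains the functional lemma. In \S\ref{sec:red} we derive Theorem \ref{th:main} from a non-density statement, Proposition \ref{prop:key}. The arithmetic half of its proof is in \S\ref{sec:aux} and the geometric half in \S\ref{sec:mult}. The corollaries are deduced in \S\ref{sec:ex}.

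\section{Embeddings and multiplicities: standard facts}\label{sec:facts}

We identify $\g(\C)$ with $\C^g$ by means of a $K$-basis, and write $\partial_1,\ldots,\partial_g$ for the corresponding invariant vector fields on $G$. By Serre \cite{Se}, $G$ has a smooth equivariant compactification $\overline G\subset\PP^N$ over $K$ with the following properties.
\begin{itemize}
\item The map $\exp$ is given by a tuple $\theta=(\theta_0,\ldots,\theta_N)$ of entire functions without common zero, such that $\theta_0(0)\neq0$ and $\log\|\theta(z)\|=O(1+|z|^2)$.
\item Let $f=\theta/\theta_0$. The ring $K[f]$ is stable under partial derivatives, and $f(0)\in K^{N+1}$.
\end{itemize}
By induction on the order of derivation, the second property gives:
\begin{equation}\label{eq:der}
\parbox{0.85\textwidth}{for a fixed $Q\in K[f]$, the numbers $\partial^\tau Q(0)\in K$ with $|\tau|\leq T$ have a common denominator $e^{O(T)}$, and their conjugates are bounded by $|\tau|!\,e^{O(T)}$.}
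\end{equation}
Addition on $G$ is a morphism. By quasi-compactness there are therefore an integer $b\geq1$ and a finite set $\calA$ of tuples $A=(A_0,\ldots,A_N)$ of bihomogeneous forms over $K$, of bidegree $(b,b)$, with the following property. For each $x\in G(\C)$, some $A\in\calA$ gives projective coordinates of the sum on a Zariski neighbourhood of $(x,0)$ in $G\times G$.

\begin{lem}[Siegel]\label{lem:siegel}
Let $\kappa=[K:\Q]$. Consider $M\geq1$ homogeneous linear equations in $M'\geq2\kappa M$ unknowns, whose coefficients are integers of $K$ with all conjugates bounded by $B\geq1$. They have a non-zero solution in rational integers bounded by $(c_KM'B)^{2\kappa M/M'}$, where $c_K$ depends only on $K$.
\end{lem}

Let $\calI$ be an ideal sheaf and $W$ an irreducible component of its zero set. We denote by $\mu(W,\calI)$ the length of $\mathcal O/\calI$ at the generic point of $W$. We use B\'ezout's inequality in the following form (see \cite[Proposition 3.3]{Ph86}, \cite[Proposition 2.3]{Fa} or \cite[\S12.3]{Fu}).

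\begin{lem}\label{lem:bezout}
Let $\calX$ be an irreducible complex projective variety, $\calL$ a very ample line bundle on it, and $\calU$ a smooth open subset. Let $\calI$ be an ideal sheaf on $\calU$ generated by global sections of $\calL$. Then
$$\sum_W\mu(W,\calI)\deg_\calL\overline W\leq\deg_\calL\calX,$$
the sum being over the components $W$ of the zero set of $\calI$ of any given dimension.
\end{lem}

Lengths are bounded from below as usual, and we recall the argument.

\begin{lem}\label{lem:length}
Let $W$ be a component of the zero set of $\calI$ in $\calU$. Let $\delta_1,\ldots,\delta_\rho$ be commuting vector fields on $\calU$ that are linearly independent modulo the tangent space of $W$ at its generic point. If $\delta^\tau\calI$ vanishes on $W$ for all $|\tau|\leq n$, then $\mu(W,\calI)\geq\binom{n+\rho}{\rho}$.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the local ring at the generic point of $W$. Consider the ring homomorphism
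$$\mathcal O\longrightarrow\C(W)[y_1,\ldots,y_\rho]/(y_1,\ldots,y_\rho)^{n+1},\qquad h\longmapsto\sum_{|\tau|\leq n}(\delta^\tau h)|_W\,\frac{y^\tau}{\tau!}.$$
It kills $\calI$. It is onto on residue fields and, by the independence assumption, on cotangent spaces. Its target being Artinian, it is onto. This target has length $\binom{n+\rho}{\rho}$.
\end{proof}

\section{The exponential map on a subvariety of $\g$}\label{sec:ax}

We call an irreducible closed subvariety $Z\subset\g(\C)$ {\em non-degenerate} if:
\begin{enumerate}
\item[$(a)$] $G$ has no quotient isomorphic to $\Ga$;
\item[$(b)$] the image of $Z$ in $\g/\vv$ lies in no translate of the Lie algebra of a proper algebraic subgroup of $G/V$.
\end{enumerate}
Both conditions may be tested over $\Qbar$, because algebraic subgroups of a semi-abelian variety are rigid. If $Z$ is non-degenerate, then so are $-Z$, any irreducible variety containing $Z$, and $Z^r\subset\Lie(G^r)$.

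\begin{lem}\label{lem:ax}
Let $Z$ be non-degenerate, $z_0$ a smooth point of $Z$, and $x_0\in G(\C)$. The germ $\{(z,x_0+\exp(z-z_0)):z\in Z\text{ near }z_0\}$ is Zariski dense in $Z\times G$.
\end{lem}

\begin{proof}
After a translation we may assume that $x_0=\exp(z_0)$. Let $\calY$ be the Zariski closure of the germ. The smooth locus $Z'$ of $Z$ is connected, so $\calY$ is irreducible and contains the whole graph of $\exp$ over $Z'$.

An algebraic vector field $\Delta$ on an open subset of $Z'$ lifts to the algebraic vector field $\Delta+\sum_j\Delta(z_j)\partial_j$. This lift is tangent to the graph, so it preserves the ideal of $\calY$. Hence, if $(z_1,x_1)\in\calY$ and $z_1\in Z'$, then $\calY$ contains the germ of $z\mapsto(z,x_1+\exp(z-z_1))$ at $z_1$. It follows that translation by $x_1-\exp(z_1)$ maps $\calY$ into itself, and so onto itself. Thus the fibre of $\calY$ over any $z\in Z'$ is $\exp(z)+H$, where $H\subset G$ is the stabilizer of $\calY$.

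Let $S=G/(H+V)$, a semi-abelian variety. The map $Z'\to S$ induced by $\exp$ has a constructible graph, so it is rational. The pull-back of an invariant $1$-form on $S$ to a complete smooth curve has at most simple poles. For curves in $Z$, this pull-back is also the differential of a linear function of $z$, which must therefore be constant. Hence the image of $Z$ in $\Lie S$ is a point, and $(b)$ gives $H+V=G$. Then $G/H$ is a vector group, and $(a)$ gives $H=G$.
\end{proof}

\section{Reduction of Theorem \ref{th:main} to a non-density statement}\label{sec:red}

The core of the paper is the following result, in which the forms have algebraic coefficients.

\begin{prop}\label{prop:key}
Assume that $g\geq1$. Let $Z\subset\g$ be a non-degenerate variety defined over $\Qbar$, and let $D\geq1$. Consider the points $u\in Z$ for which there are an extension $L/K$ of degree at most $D$ and a form $\phi$ of degree $D$ over $L$, not identically zero on $G$, with $u\in\g(L)$ and $\phi(\exp(u))=0$. These points are not Zariski dense in $Z$.
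\end{prop}

In this section we deduce Theorem \ref{th:main} from it. We may enlarge $K$ at any time, since $[LK':K']\leq[L:K]$.

\begin{proof}[Proof of Theorem \ref{th:main}]
There are countably many pairs $(u_0,H)$. If the theorem were false, we could enumerate them and choose, for each $i$, a relation $(u_i,\phi_i)$ of size $D$ that is accounted for by none of the first $i$ pairs. So it is enough to prove that {\em any sequence $(u_i,\phi_i)_{i\geq1}$ of relations of size $D$ has infinitely many terms accounted for by a single pair.}

Pass to a subsequence such that the Zariski closure $Z_0$ of the $u_i$ is minimal. Then $Z_0$ is irreducible, and every further subsequence is dense in it. Let $H$ be minimal among the connected algebraic subgroups over $\Qbar$ such that
$$Z_0\subset u_1+\Lie H+\vv.$$
Choose a linear projection ${\rm pr}$, defined over $\Qbar$, from $\Lie H+\vv$ onto $\Lie H$, with kernel contained in $\vv$. Enlarge $K$ so that $u_1$, $H$ and ${\rm pr}$ are defined over $K$, and write
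$$u_i=u_1+h_i+w_i,\qquad h_i={\rm pr}(u_i-u_1)\in\Lie H,\quad w_i\in\vv.$$

Let $Z$ be the closure of ${\rm pr}(Z_0-u_1)$. It is irreducible and contains $0$. We claim that it is non-degenerate for the group $H$. If $H$ had a quotient $\Ga$, the identity component $H'$ of the kernel would satisfy $H'+V=H+V$, contradicting the minimality of $H$. If $(b)$ failed, the identity component of the preimage in $H$ of the corresponding subgroup would contradict it too.

It remains to show that $\phi_i$ vanishes on $\exp(u_i)+H$ for infinitely many $i$. Suppose not. Discarding finitely many terms, we may assume that it never does. Then $H\neq0$, and the $h_i$ are still dense in $Z$. We shall eliminate the numbers $\xi_l$ and the point $\exp(u_1)$ between $r=g+t+1$ of our relations.

Write $\phi_i=\sum_l\xi_l\phi_{i,l}$. For $x\in G(\C)$ and $\eta\in\C^t$, let
$$B_i(x,\eta)=\Big\{y\in H(\C):\sum_l\eta_l\,\phi_{i,l}\big(x+\exp(w_i)+y\big)=0\Big\}.$$
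Given $\mathbf i=(i_1,\ldots,i_r)$, let $E_{\mathbf i}\subset H^r$ be the union of the products $B_{i_1}(x,\eta)\times\cdots\times B_{i_r}(x,\eta)$, taken over all $(x,\eta)$ for which each factor is different from $H(\C)$. The choice $(x,\eta)=(\exp(u_1),\xi)$ shows that $E_{\mathbf i}$ contains $\exp(h_{i_1},\ldots,h_{i_r})$. Moreover
$$\dim E_{\mathbf i}\leq g+t+r(\dim H-1)<\dim H^r.$$

Since $\exp$ is algebraic on $\vv$, the sets $E_{\mathbf i}$ are fibres of a single constructible family defined over $K$. Its parameters are the $w_{i_k}$ and the coefficients of the $\phi_{i_k,l}$. Embed $H^r$ as in \S\ref{sec:facts}. By Noetherian induction on the parameter space, there is an integer $D'$, independent of $\mathbf i$, such that $E_{\mathbf i}$ lies in the zero set of a form of degree $D'$ that is not identically zero on $H^r$.

The parameters and the $h_{i_k}$ are defined over a field $L_{\mathbf i}$ with $[L_{\mathbf i}:K]\leq D^r$. The closure of $E_{\mathbf i}$ is then defined over $L_{\mathbf i}$, so the form can be chosen over $L_{\mathbf i}$. Multiplying it by a power of $X_0$, we may assume that $D'\geq D^r$. The tuples $(h_{i_1},\ldots,h_{i_r})$ are Zariski dense in the non-degenerate variety $Z^r$. This contradicts Proposition \ref{prop:key} applied to $H^r$ and $D'$.
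\end{proof}

\section{An auxiliary polynomial common to all relations}\label{sec:aux}

We now begin the proof of Proposition \ref{prop:key}, and assume that the points in question are dense in $Z$.

Choose forms of degree $D$ over $K$ that make up a basis of the forms of degree $D$ modulo those vanishing on $G$. A point $c$ of the corresponding projective space defines, up to a scalar, a form $\phi_c$ that is not identically zero on $G$. Consider the pairs $(u,c)$ with $u\in Z$ and $\phi_c(\exp(u))=0$ that are defined over an extension of $K$ of degree at most $D$. Their Zariski closure has an irreducible component $Y$ which dominates $Z$, and the pairs lying on $Y$ are dense in $Y$.

Let $C$ be the closure of the projection of $Y$ to the second factor. Enlarge $K$ so that $C$ is defined over $K$. Let $C_0$ be a dense smooth affine open subset of $C$ on which some coordinate does not vanish, and normalize this coordinate to be $1$. We denote by $\Sigma$ the set of our pairs $(u,c)\in Y$ such that $c\in C_0$. It is dense in $Y$. Put
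$$m=g+\dim C,\qquad s=g+m,\qquad d=D\,[K:\Q],\qquad\lambda=2d(s+1)+2.$$

\begin{prop}\label{prop:aux}
There is an integer $k\geq1$ with the following property. For any finite subset $\Sigma'\subset\Sigma$ and any sufficiently large $n$, there is a polynomial $P(z,X,c)$, of degree at most $n$ in $z$ and bihomogeneous of bidegree $(k,k)$ in $(X,c)$, which is not identically zero on $\C^g\times\overline G\times C$ and satisfies
\begin{equation}\label{eq:van}
\partial_w^\tau\big[P(-u+w,f(w),c)\big]_{w=0}=0\qquad\text{for all }(u,c)\in\Sigma'\text{ and }|\tau|\leq sn.
\end{equation}
\end{prop}

It is essential that $k$ does not depend on $\Sigma'$.

\begin{proof}
\emph{Construction of $P$.} Let $\Gamma$ be the reduced subvariety of $\overline G\times C$ defined by $\phi_c(X)=0$. It is defined over $K$ and has dimension at most $m-1$. There are constants $c_1,c_2>0$ such that, for every large $k$:
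\begin{itemize}
\item some set $\mathcal M$ of at least $c_1k^m$ monomials of bidegree $(k,k)$ is linearly independent on $\overline G\times C$;
\item the forms of bidegree $(bk,k)$ restrict to a space of dimension at most $c_2k^{m-1}$ on $\Gamma$.
\end{itemize}
We fix $k$ so large that, in addition,
\begin{equation}\label{eq:k}
4\lambda\,[K:\Q]\,|\calA|\,\lambda^gc_2k^{m-1}\leq c_1k^m/g!.
\end{equation}
From now on, implied constants may depend on $k$ and on $\Sigma'$, but not on $n$. Let $T=\lambda n$, and look for
$$P(z,X,c)=\sum_{|\nu|\leq n}\ \sum_{R\in\mathcal M}p_{\nu,R}\,z^\nu R(X,c),\qquad p_{\nu,R}\in\Z.$$
For $A\in\calA$ and $\tau\in\N^g$, put
\begin{equation}\label{eq:PA}
P_{A,\tau}(z,X,c)=\partial_w^\tau\big[P\big(z+w,A(X,f(w)),c\big)\big]_{w=0}.
\end{equation}
Whatever $\tau$ is, this polynomial has degree at most $n$ in $z$ and bidegree $(bk,k)$ in $(X,c)$. We require that
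\begin{equation}\label{eq:cond}
P_{A,\tau}(0,X,c)\text{ vanishes on }\Gamma\qquad\text{for all }A\in\calA\text{ and }|\tau|<T.
\end{equation}

Express these restrictions in a fixed $K$-basis. We get $M\leq|\calA|T^gc_2k^{m-1}$ linear equations in $M'\geq c_1k^mn^g/g!$ unknowns. By \eqref{eq:der} and Leibniz' formula, after denominators are cleared, the conjugates of their coefficients are bounded by
$$T!\,e^{O(n)}=\exp(\lambda n\log n+O(n)).$$
By \eqref{eq:k} we have $2[K:\Q]M/M'\leq1/(2\lambda)$. For large $n$, Lemma \ref{lem:siegel} therefore provides a non-zero solution with
\begin{equation}\label{eq:height}
|p_{\nu,R}|\leq n^n.
\end{equation}

\emph{Analytic upper bound.} Let $(u,c)\in\Sigma'$, and consider the entire function
$$F(w)=P(w,\theta(u+w),c),\qquad w\in\C^g.$$
Choose $A\in\calA$ valid near $(\exp(u),0)$. For $w$ near $0$ we have $A(\theta(u),f(w))=\varrho(w)\,\theta(u+w)$, where $\varrho$ is holomorphic and $\varrho(0)\neq0$. Since $(\exp(u),c)\in\Gamma$, condition \eqref{eq:cond} shows that $F$ vanishes to order at least $T$ at $w=0$.

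On the ball $|w|\leq\sqrt n$ we have $\log\|\theta(u+w)\|=O(n)$. With \eqref{eq:height}, this gives $\log|F(w)|\leq\frac32n\log n+O(n)$ on that ball. By Schwarz' lemma,
$$\log|F(w)|\leq\frac{3-\lambda}{2}\,n\log n+O(n)\qquad\text{for }|w+u|\leq1.$$
Let $\gamma$ be the left-hand side of \eqref{eq:van}, for some $|\tau|\leq sn$. Near $w=0$ we have
$$P(-u+w,f(w),c)=\theta_0(w)^{-k}F(-u+w).$$
Cauchy's inequality on a fixed small polydisc then yields
\begin{equation}\label{eq:upper}
\log|\gamma|\leq\Big(s+\frac{3-\lambda}2\Big)n\log n+O(n)=-\Big((d-1)(s+1)+\frac12\Big)n\log n+O(n).
\end{equation}

\emph{Arithmetic lower bound.} The number $\gamma$ lies in $K(u,c)$, which has degree at most $d$ over $\Q$. By \eqref{eq:der} and \eqref{eq:height}, it has a denominator $e^{O(n)}$, and its conjugates are bounded by
$$n^n(sn)!\,e^{O(n)}=\exp((s+1)n\log n+O(n)).$$
If $\gamma\neq0$, taking the norm gives $\log|\gamma|\geq-(d-1)(s+1)n\log n-O(n)$. This contradicts \eqref{eq:upper} when $n$ is large. Hence $\gamma=0$.
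\end{proof}

\section{Completion of the proof of Proposition \ref{prop:key}: a multiplicity estimate}\label{sec:mult}

We keep the notation of \S\ref{sec:aux}. The constants $c_3,c_4,c_5$ below depend on $k$, but neither on $\Sigma'$ nor on $n$. The set $\Sigma'$ will be chosen at the end.

Fix $A\in\calA$ valid near $(0,0)$. Let $U$ be a Zariski neighbourhood of $0$ in $G$ such that, for $x\in U$, the formula $A$ is valid near $(x,0)$ and neither $X_0$ nor $A_0(X,f(0))$ vanishes at $x$. Put
$$\calX=\PP^g\times\overline G\times C,\qquad\calU=\A^g\times U\times C_0,\qquad\calL=\mathcal O(n,bk,k).$$
Then $\dim\calX=s$ and $\deg_\calL\calX=c_3n^g$. Let $p\neq0$ be the regular function on $\calU$ obtained by setting $X_0=1$ in $P$. Consider the commuting vector fields
$$\delta_j=\frac{\partial}{\partial z_j}+\partial_j\qquad(1\leq j\leq g),$$
and let $\mathcal F$ be the distribution they span.

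For $0\leq\ell\leq s$, let $\calI_\ell$ be the ideal sheaf on $\calU$ generated by the $\delta^\tau p$ with $|\tau|\leq\ell n$. For $x\in U$ and $w$ near $0$ we have
$$P\big(z+w,A(x,f(w)),c\big)=A_0(x,f(w))^k\,p(z+w,x+\exp(w),c).$$
By Leibniz' formula, $\calI_\ell$ is thus also generated by the polynomials \eqref{eq:PA} with $|\tau|\leq\ell n$. These are global sections of $\calL$.

By \eqref{eq:van}, each point $(-u,0,c)$ with $(u,c)\in\Sigma'$ is a zero of all the $\calI_\ell$. The dimensions at this point of the zero sets of $\calI_0,\ldots,\calI_s$ form a non-increasing sequence of $s+1$ integers between $0$ and $s-1$. Two consecutive ones are therefore equal, so the point lies on a common irreducible component of the zero sets of $\calI_\ell$ and $\calI_{\ell+1}$, for some $\ell<s$.

Let $\calW$ be the set of all such common components, for all $\ell<s$. For $W\in\calW$, let $W_z\subset\A^g$ and $W_c\subset C_0$ be the closures of its projections.

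\begin{lem}\label{lem:comp}
If $n$ is large enough, then $|\calW|\leq c_4$, and each $W\in\calW$ has the following properties.
\begin{enumerate}
\item[$(i)$] For every $(z_0,x_0,c)$ in a dense open subset of $W$, the variety $W$ contains the germ $\{(z,x_0+\exp(z-z_0),c):z\in W_z\text{ near }z_0\}$.
\item[$(ii)$] We have $\deg W_z\leq c_4$ and $\deg W_c\leq c_4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\in\calW$ be attached to the index $\ell$, and let $e=\dim W_z$. Let $\rho$ be the codimension of $\mathcal F\cap TW$ in $\mathcal F$ at the generic point of $W$. The projection to $\A^g$ is injective on $\mathcal F$ and maps $TW$ into $TW_z$. Hence $\rho\geq g-e$.

For $|\tau|\leq n$ we have $\delta^\tau\calI_\ell\subset\calI_{\ell+1}$, which vanishes on $W$. Applying Lemma \ref{lem:length} to $\rho$ suitable fields among the $\delta_j$, we get $\mu(W,\calI_\ell)\geq n^\rho/g!$. Next, $\deg_\calL\overline W$ is a combination of mixed degrees with positive coefficients, and the dominant map $W\to W_z$ gives $\deg_\calL\overline W\geq n^e$. Summing the inequality of Lemma \ref{lem:bezout} over the $s$ values of $\ell$ and the $s$ possible dimensions, we obtain
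\begin{equation}\label{eq:bez}
\sum_{W\in\calW}n^{\rho+e}\cdot\frac{\deg_\calL\overline W}{n^e}\leq c_4n^g,\qquad\text{where }c_4=g!\,s^2c_3.
\end{equation}
For $n>c_4$, this forces $\rho=g-e$ and $\deg_\calL\overline W\leq c_4n^e$ for every $W$. It also gives $|\calW|\leq c_4$.

The equality $\rho=g-e$ means that, on a dense open subset of $W$, the distribution $\mathcal F\cap TW$ is the lift to $\mathcal F$ of the tangent bundle of $W_z$. Its integral manifolds are the germs in $(i)$. This proves $(i)$.

By $(i)$, the projection $W\to W_z\times W_c$ is dominant. Consider the mixed degree of $\overline W$ with $e$ hyperplanes from $\PP^g$, $\dim W_c$ hyperplanes from $C$, and the remaining ones from $\overline G$. It is at least $\deg W_z\deg W_c$. Hence $n^e\deg W_z\deg W_c\leq\deg_\calL\overline W\leq c_4n^e$, which proves $(ii)$.
\end{proof}

\begin{lem}\label{lem:proper}
No $W\in\calW$ satisfies both $W_z\supset-Z$ and $W_c=C_0$.
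\end{lem}

\begin{proof}
Suppose that $W$ does. Then $W_z$ is non-degenerate. By Lemma \ref{lem:ax} and Lemma \ref{lem:comp}$(i)$, $W$ contains $W_z\times U\times\{c\}$ for a dense set of $c\in C_0$. Thus $W=W_z\times U\times C_0$.

The functions $\delta^\tau p$ with $|\tau|\leq n$ vanish on $W$. The fields $\partial_j$ are tangent to $W$ and commute with the $\delta_j$, and $\partial/\partial z_j=\delta_j-\partial_j$. So all partial derivatives of $p$ with respect to $z$, of order at most $n$, vanish on $W_z\times U\times C_0$. Since $p$ is a polynomial of degree at most $n$ in $z$, we get $p=0$. This is a contradiction.
\end{proof}

We can now conclude. A variety of degree at most $c_4$ is cut out by polynomials of degree at most $c_4$. By Lemmas \ref{lem:comp} and \ref{lem:proper}, each $W\in\calW$ therefore yields one of the following:
\begin{itemize}
\item a polynomial in $u$, of degree at most $c_4$, which vanishes on $-W_z$ but not identically on $Z$;
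\item a polynomial in $c$, of degree at most $c_4$, which vanishes on $W_c$ but not identically on $C_0$.
\end{itemize}
None of these polynomials is identically zero on $Y$, because $Y$ dominates $Z$ and $C$. As $Y$ is irreducible, neither is their product. This product has degree at most $c_5=c_4^2$ and vanishes on $\Sigma'$.

The polynomials in $(u,c)$ of degree at most $c_5$ form a finite-dimensional space, and $\Sigma$ is dense in $Y$. So there is a finite subset $\Sigma'\subset\Sigma$ such that any of them vanishing on $\Sigma'$ vanishes on $Y$. Since $c_5$ does not depend on $\Sigma'$, we may apply the above to this set and a large $n$. This gives a contradiction, which proves Proposition \ref{prop:key} and hence Theorem \ref{th:main}. \qed

\section{Examples}\label{sec:ex}

We take $t=1$ and $\xi_1=1$, and make one remark first. Let $F_1,\ldots,F_g\in K(G)$ be algebraically independent, and write them as quotients of forms with a common denominator $\psi$. For a non-zero $Q\in\Z[Y_1,\ldots,Y_g]$ of degree at most $d$, the section $\psi^dQ(F_1,\ldots,F_g)$ is given by a form over $K$ of fixed degree that is not identically zero on $G$. This form vanishes wherever the $F_i$ are regular and $Q(F_1,\ldots,F_g)=0$. After multiplication by a power of $X_0$, it provides a relation of bounded size at any such point $\exp(u)$ with $u$ of bounded degree. A pair $(u_j,H_j)$ accounting for this relation has $H_j\neq G$.

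\begin{proof}[Proof of Corollary \ref{cor:simple}]
Here $\vv=0$, and the only proper connected subgroup of $G$ is $0$. If some $F_i$ is not regular at $\exp(u)$, then $\psi(\exp(u))=0$, which is again a relation of bounded size. Theorem \ref{th:main} shows that every exceptional $u$ is one of the finitely many $u_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ell}]
By Theorem \ref{th:lang}, no non-zero algebraic number is a pole of $\wp$ or $\zeta$.

For $(i)$ and $(ii)$, take $G=E^2$ and $G=\Gm\times E$ respectively, with $u=(\alpha,\beta)$. The pairs $(u_j,H_j)$ with $H_j=0$ account for finitely many $u$. Suppose that $H_j$ has dimension $1$. Then $\exp(u)+H_j$ is a component of the zero set of a form with algebraic coefficients, so it is defined over $\Qbar$. The image of $\exp(u)$ in $G/H_j$ is therefore algebraic, and Theorem \ref{th:lang} gives $u\in\Lie H_j$. In case $(i)$, this means that $\alpha$ and $\beta$ are linearly dependent over ${\rm End}\,E$. In case $(ii)$, it means that $\alpha\beta=0$. Both are excluded.

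For $(iii)$, let $G$ be the universal vector extension of $E$. In suitable coordinates $(z,y)$ on $\g$, we have $\vv=\{z=0\}$, and $\wp(z)$ and $y+\zeta(z)$ come from algebraically independent rational functions on $G$. Take $u=(\alpha,0)$. The extension is not split, so its only proper connected subgroups are $0$ and $V$. Hence $u$ lies in finitely many classes modulo $\vv$, and $\alpha$ takes finitely many values.
\end{proof}

\noindent Keywords: Lindemann-Weierstrass theorem, Commutative algebraic groups, Abelian functions, Multiplicity estimates.

\medskip

\noindent MSC 2020: 11J85, 11J89, 11J95, 14L10.

\end{document}
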